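# Regularity of critical points of $L^p$ curvature functionals in all dimensions, down to the scale-invariant exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuwert, Lamm and Li proved that critical surfaces of $\int(1+|H|^2)^{p/2}$ and $\int(1+|A|^2)^{p/2}$ are analytic when $p>2$. We treat $m$-dimensional weak immersions of any codimension. For $p\ge m$, including the scale-invariant exponent $p=m$, critical points of the first functional are analytic. Those of the second are analytic outside a closed $\mathcal H^{m-2}$-null set. The condition $p\ge m$ for full regularity is sharp in every dimension. For $C^1$ immersions the same conclusions hold for every $p>1$.

## 1. Introduction

Let $2\le m<n$ and $1<p<\infty$. All results are local, so we work on an open set $\Omega\subset\mathbb R^m$. A *weak immersion* is a map
$$f\in W^{2,p}_{\rm loc}\cap W^{1,\infty}_{\rm loc}(\Omega,\mathbb R^n)$$
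whose metric $g_{ij}=\partial_if\cdot\partial_jf$ is locally uniformly positive definite. For $p>m$ these are the usual $W^{2,p}$ immersions. For $p\le m$ their tangent planes can be discontinuous.

Let $P$ be the orthogonal projection onto the tangent space and put $N=I-P$. Write
$$A_{ij}=N\partial_{ij}f,\qquad H=g^{ij}A_{ij},\qquad A^\circ=A-\tfrac1m gH .$$
We consider the six functionals
$$\mathcal F(f)=\int(\mu+|Z|^2)^{p/2}\,d\mathrm{vol}_g,\qquad \mu\in\{0,1\},\quad Z\in\{H,A,A^\circ\}.\tag{1.1}$$
For $\mu=1$, the choices $Z=H$ and $Z=A$ give the functionals $\mathcal W^p$ and $\mathcal E^p$ of [KLL], up to a constant factor. We call $f$ *critical* if $\frac{d}{dt}\big|_{t=0}\mathcal F(f+t\varphi)=0$ for all $\varphi\in C_c^\infty(\Omega,\mathbb R^n)$, the integral being taken over the support of $\varphi$.

We say that $f$ is a *$C^{l,\alpha}$ graph* (or an *analytic graph*) near $x$ if, after a rigid motion, $f=(\phi,u\circ\phi)$ near $x$. Here $\phi$ is bi-Lipschitz onto an open subset of $\mathbb R^m$, and $u$ is $C^{l,\alpha}$ (or real analytic). Let $\operatorname{Sing}f$ be the closed set of points near which $f$ is not an analytic graph.

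### Previous results

* Kuwert, Lamm and Li [KLL, Theorem 1.1] proved $\operatorname{Sing}f=\emptyset$ for $\mathcal W^p$ and $\mathcal E^p$ when $m=2$ and $p>2$.
* The case $m=p=2$ is due to Rivière [R] for the Willmore energy; see Mondino–Rivière [MR] for lower-order terms. Bernard and Rivière [BR] treated more general critical and subcritical surface energies.
* For $p>m$, Mondino [M] constructed varifold minimizers of $\int|H|^p$ and $\int|A|^p$ in suitable Riemannian manifolds.
* Bernard, Lan, Martino and Rivière [BLMR] ($m=4$) and Lan [L] (all even $m$) proved regularity for scale-invariant energies with the quadratic leading term $\int|\nabla^{m/2-1}A|^2$, in the class $W^{m/2+1,2}$. For $m\ge3$ these energies do not include (1.1).

### New results

**Theorem 1.** *Let $f$ be a weak immersion. Assume either that $p\ge m$, or that $p>1$ and $f\in C^1$.*

* (a) *If $f$ is critical for $\mathcal W^p$, then $\operatorname{Sing}f=\emptyset$.*
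* (b) *If $f$ is critical for $\mathcal E^p$, then $\mathcal H^{m-2}(\operatorname{Sing}f)=0$. In particular, $\operatorname{Sing}f=\emptyset$ if $m=2$.*
* (c) *If $f$ is critical for $\int|H|^p$, then it is a $C^{2,\beta}$ graph near every point, for all $\beta\in(0,1)$ with $\beta\le\frac1{p-1}$. It is analytic where $H\ne0$, and everywhere if $p=2$.*

The endpoint $p=m$ rests on the next theorem. It covers in particular $\int|H|^m$, $\int|A|^m$ and the conformally invariant energy $\int|A^\circ|^m$.

**Theorem 2.** *Let $p=m$. A weak immersion that is critical for any of the functionals (1.1) is a $C^{1,\alpha}$ graph near every point, for some $\alpha>0$.*

**Theorem 3.** *Let $m\ge2$ and $1<p<m$. There is a weak immersion $\mathbb R^m\to\mathbb R^{m(m+1)/2}$ that is critical for all the functionals (1.1) and is not a graph near $0$. If $m\ge3$, its tangent plane is discontinuous at $0$.*

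The main theorem of [KLL] is the case $m=2<p$ of Theorem 1(a),(b). To my knowledge, Theorems 1 and 2 are new for every $m\ge3$, and Theorem 1 is also new for surfaces when $1<p<2$. I do not know whether the singular set in (b) can be nonempty when $m\ge3$.

For Theorem 2 we use the conservation laws coming from translations and rotations, as in [R, B, BLMR, L]. The new point is that a theorem of Bourgain and Brezis provides a potential in the *strong* space $L^{m/(m-1)}$, which can be paired with $A$. The energy density then has a div-curl structure, much as for harmonic maps into spheres in Hélein's argument. No conformal or harmonic coordinates are needed. Theorem 1 follows from Theorem 2 and from two regularity results for graphs of small slope, valid for all $p>1$ (Propositions 4.1 and 5.1).

**Notation.** We write $\langle q\rangle=(1+|q|^2)^{1/2}$ and $p'=p/(p-1)$. Mean values are denoted by $\operatorname{avg}_Bv$ or $v_B$. The symbol $\sim$ means comparability up to constants. Repeated indices are summed. We use standard Calderón–Zygmund, Schauder and Morrey–Campanato theory, and the usual iteration lemmas, as in [GT, G, Mo].

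## 2. The Euler–Lagrange equation

Write $\mathcal F(f)=\int L(Df,D^2f)\,dx$, with $L=L(\xi,q)$. Put $S^{ij}=\partial L/\partial q_{ij}$, which is symmetric in $i,j$, and $Y^i=\partial L/\partial\xi_i$. The tensor $Z$ is linear in $q$, with coefficients smooth in $\xi$. Hence, locally along $f$,
$$|S|\le C\langle A\rangle^{p-1},\qquad |Y|\le C\langle A\rangle^{p-1}\langle D^2f\rangle .\tag{2.1}$$
A critical point satisfies
$$\int S^{ij}\cdot\partial_{ij}\varphi+Y^i\cdot\partial_i\varphi=0 .\tag{2.2}$$
Since $S\in L^{p'}_{\rm loc}$ and $Y\in L^1_{\rm loc}$, mollification and dominated convergence extend (2.2), and criticality, to all compactly supported $\varphi\in W^{2,p}\cap W^{1,\infty}$.

Rotation invariance of $L$ gives, for every antisymmetric $n\times n$ matrix $\Theta$,
$$S^{ij}\cdot\Theta\,\partial_{ij}f+Y^i\cdot\Theta\,\partial_if=0\quad\text{a.e.}\tag{2.3}$$
Since $Z$ depends only on the normal part of $q$,
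$$S^{ij}\cdot A_{ij}=p\sqrt{\det g}\,(\mu+|Z|^2)^{(p-2)/2}|Z|^2.\tag{2.4}$$
Differentiating $P^2=P$ and $P\partial_if=\partial_if$ gives
$$P(\partial_jP)P=0,\qquad N(\partial_jP)N=0,\qquad(\partial_jP)\partial_if=A_{ij}.\tag{2.5}$$
In particular $|DP|\sim|A|$.

## 3. The scale-invariant exponent

We use two known results.

**Bourgain–Brezis** [BB, Theorem 5]. For every $X\in C_c^\infty(\mathbb R^m,\mathbb R^m)$, regarded as a 1-form, there is a 1-form $X'$ with $dX'=dX$ and
$$\|X'\|_{L^\infty}+\|DX'\|_{L^m}\le C(m)\|dX\|_{L^m}.\tag{3.1}$$

**Div-curl estimate.** Let $J\in L^{m'}(B_{2R},\mathbb R^m)$ be divergence free, $v\in W^{1,m}(B_{2R})$ and $w\in W^{1,m}_0\cap L^\infty(B_R)$. Then
$$\Big|\int (J\cdot Dv)\,w\Big|\le C(m)\|J\|_{L^{m'}(B_{2R})}\|Dv\|_{L^m(B_{2R})}\|Dw\|_{L^m(B_R)}.\tag{3.2}$$
On $\mathbb R^m$ this follows from [CLMS], $\mathcal H^1$–BMO duality and the embedding $\dot W^{1,m}\subset\mathrm{BMO}$. To localize, cut off $v-v_{B_{2R}}$ and $J$ outside $B_R$, and correct the divergence on $B_{2R}\setminus B_R$ with Bogovskiĭ's operator.

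### 3.1 Two linear lemmas

**Lemma 3.1.** *Let $S^{ij}=S^{ji}\in L^{m'}(B_{2R})$ and $Y^i\in L^1(B_{2R})$ satisfy (2.2). Then there are $K^{ij}\in L^{m'}(B_R)$ such that $K^{ij}+K^{ji}=2S^{ij}$,*
$$\|K\|_{L^{m'}(B_R)}\le C\big(\|S\|_{L^{m'}(B_{2R})}+\|Y\|_{L^1(B_{2R})}\big),$$
*and, for all $X\in W^{1,m}\cap L^\infty$ with compact support in $B_R$,*
$$\int K^{ij}\cdot\partial_jX_i+Y^i\cdot X_i=0.\tag{3.3}$$

*Proof.* By scaling take $R=1$, and treat each of the $n$ components separately. Put
$$T(X)=\int S^{ij}\partial_jX_i+Y^iX_i.$$
Let $X\in C_c^\infty(B_1,\mathbb R^m)$, and write $X=X'+D\psi$ with $X'$ as in (3.1). On the connected annulus $B_2\setminus B_1$ we have $D\psi=-X'$. After subtracting a constant, $|\psi|\le C\|X'\|_{L^\infty}$ there.

Take $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. Then
$$X=\chi X=(\chi X'-\psi D\chi)+D(\chi\psi).$$
By (2.2), $T(D(\chi\psi))=0$. The first summand is bounded in $W^{1,m}\cap L^\infty$ by $C\|dX\|_{L^m}$. Therefore
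$$|T(X)|\le C(\|S\|_{L^{m'}}+\|Y\|_{L^1})\|dX\|_{L^m}.$$
By Hahn–Banach, $T(X)=\int\Lambda^{ij}\partial_jX_i$ for an antisymmetric $\Lambda\in L^{m'}(B_1)$ with the corresponding bound. Set $K=S-\Lambda$. Then (3.3) holds for smooth $X$, and in general by mollification. ∎

The next lemma is a first-order version of the estimate of Chiarenza, Frasca and Longo [CFL].

**Lemma 3.2.** *Let $\mathcal K$ be a compact set of linear maps $c:\mathbb R^d\otimes\mathbb R^m\to\mathbb R^{d'}$ such that $c(z\otimes\zeta)\neq0$ whenever $z,\zeta\ne0$. There are $\delta,C>0$ with the following property. If $B$ is a ball, $c\in W^{1,m}(B,\mathcal K)$ and $\|Dc\|_{L^m(B)}\le\delta$, then*
$$\|Dv\|_{L^m}\le C\|c\,Dv\|_{L^m}\qquad\text{for all }v\in W^{1,m}_0(B,\mathbb R^d).$$

*Proof.* Extend $v$ by zero, and extend $c$ by inversion in $\partial B$. By conformal invariance of $\int|Dc|^m$ and Poincaré's inequality, $[c]_{\mathrm{BMO}(\mathbb R^m)}\le C\delta$.

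For constant $c_0\in\mathcal K$ we have $Dv=T_{c_0}(c_0Dv)$, where $T_{c_0}$ is a smooth $0$-homogeneous Fourier multiplier with bounds uniform in $c_0$. Fix $1<s<t<m$ and a ball $B'$. Splitting $c_0Dv$ into its parts inside and outside $2B'$ gives the usual Calderón–Zygmund estimate
$$\operatorname{avg}_{B'}|Dv-(Dv)_{B'}|\le C\sum_{j\ge1}2^{-j}\big(\operatorname{avg}_{2^jB'}|c_0Dv|^s\big)^{1/s}.$$
Choose $c_0\in\mathcal K$ with $|c_0-c_{B'}|\le C\delta$. Let $\mathcal M_tF=(\mathcal M|F|^t)^{1/t}$, where $\mathcal M$ is the maximal operator. The Hölder and John–Nirenberg inequalities give
$$\big(\operatorname{avg}_{2^jB'}|(c_0-c)Dv|^s\big)^{1/s}\le Cj\delta\,\inf_{B'}\mathcal M_t(Dv).$$
Hence the sharp maximal function satisfies
$$(Dv)^\#\le C\mathcal M_t(cDv)+C\delta\mathcal M_t(Dv).$$
Apply the Fefferman–Stein and Hardy–Littlewood inequalities in $L^m$, and absorb the last term. ∎

### 3.2 Continuity of the tangent plane

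**Proposition 3.3.** *If $p=m$ and $f$ is critical for (1.1), then $P$ is locally Hölder continuous.*

*Proof.* We use concentric balls centred in a fixed compact set, with $r\le r_0$. Constants may depend on the local bounds for $g$ and $g^{-1}$. By absolute continuity, $\int_{B_{16r}}\langle D^2f\rangle^m$ is as small as we wish if $r_0$ is small. Put
$$e(r)=\int_{B_r}(1+|DP|^m),\qquad E=e(16r),\qquad a=\|DP\|_{L^m(B_{4r}\setminus B_r)}.$$
Let $\bar P$ be the mean of $P$ on $B_{4r}\setminus B_r$. Then $\|P-\bar P\|_{L^m(B_{4r}\setminus B_r)}\le Cra$.

*Step 1: a conserved current in $L^{m'}$.* By (2.1) and Hölder's inequality, $\|S\|_{L^{m'}}+\|Y\|_{L^1}\le CE^{1/m'}$ on $B_{16r}$. Take $K$ on $B_{8r}$ from Lemma 3.1, and define antisymmetric matrices
$$J^j=K^{ij}\otimes\partial_if-\partial_if\otimes K^{ij}.$$
They satisfy $\|J\|_{L^{m'}(B_{8r})}\le CE^{1/m'}$.

In (3.3) take $X_i=\Theta\,\partial_if$, with $\Theta\in C_c^\infty(B_{8r})$ antisymmetric. Since $\partial_{ij}f$ is symmetric in $i,j$, we have $K^{ij}\cdot\Theta\partial_{ij}f=S^{ij}\cdot\Theta\partial_{ij}f$. So (2.3) leaves
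$$\int K^{ij}\cdot(\partial_j\Theta)\partial_if=0.$$
This says that $\partial_jJ^j=0$.

*Step 2: the energy density.* By (2.5), the matrix $(\partial_jP)P$ maps $\partial_if$ to $A_{ij}$ and takes values in the normal space. With $:$ denoting the inner product of matrices, this gives the key identity
$$J^j:(\partial_jP)P=K^{ij}\cdot A_{ij}=S^{ij}\cdot A_{ij}.\tag{3.4}$$
By (2.4) and $m\ge2$, the right side is at least $c|Z|^m$.

Let $\eta$ be a cutoff function for $B_{2r}\subset B_{4r}$. Since $J$ is divergence free,
$$\int\eta\,J^j:(\partial_jP)P=\int J^j:(\partial_jP)\,\eta(P-\bar P)-\int\partial_j\eta\;J^j:(P-\bar P)\bar P .$$
Apply (3.2) componentwise to the first integral, and Hölder's inequality to the second. We obtain
$$\int_{B_{2r}}|Z|^m\le CE^{1/m'}\big(E^{2/m}+a\big).\tag{3.5}$$

*Step 3: from $Z$ to $DP$.* For a function $v$ with values in the symmetric $n\times n$ matrices, put $b_{ij}=N(\partial_iv)\partial_jf$ and
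$$c(Df)Dv=\Big(P(\partial_iv)P,\ \ N(\partial_iv)N,\ \ b_{ij}-b_{ji},\ \ Z(b^{\rm sym})\Big).$$
Here $Z(\cdot)$ is the $g$-trace, the identity or the trace-free part, according to the functional.

The symbol of this operator is injective. Indeed, suppose it vanishes for $\partial_iv=\zeta_iz$ with $\zeta\ne0$. Then $PzP=NzN=0$, and the symmetry of $b$ forces $b_{ij}=\zeta_i\zeta_jy$ for some vector $y$. Since $m\ge2$, the condition $Z(b)=0$ gives $y=0$ in all three cases. Thus $NzP=0$, and $z=0$ because $z$ is symmetric.

The coefficient $c(\xi)$ is smooth in $\xi$, and $Df$ stays in a compact set of injective matrices. So Lemma 3.2 applies on $B_{2r}$ if $r_0$ is small. By (2.5), $c(Df)DP=(0,0,0,Z)$. Take $v=\tilde\eta(P-\bar P)$, where $\tilde\eta$ is a cutoff for $B_r\subset B_{2r}$. This gives
$$\int_{B_r}|DP|^m\le C\int_{B_{2r}}|Z|^m+Ca^m.\tag{3.6}$$

*Step 4: hole filling.* We have $a^m+r^m\le C(E-e(r))$. For small $r_0$, (3.5), (3.6) and Young's inequality give
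$$e(r)\le C\big(E^{1+1/m}+E^{1/m'}a+a^m+r^m\big)\le\tfrac12E+C_1\big(E-e(r)\big).$$
Hence $e(r)\le\frac{C_1+1/2}{C_1+1}\,e(16r)$. Iteration yields $e(r)\le Cr^{m\alpha}$ for some $\alpha>0$, locally uniformly in the centre. Morrey's Dirichlet growth theorem gives $P\in C^{0,\alpha}_{\rm loc}$. ∎

### 3.3 Passing to graphs

**Lemma 3.4.** *Let $f$ be critical for (1.1). Suppose that $f\in C^1$, or that $p=m$. Then for every $x_0$ and $\varepsilon>0$, after a rigid motion, $f=(\phi,u\circ\phi)$ near $x_0$. Here $\phi$ is bi-Lipschitz onto an open set, $u\in C^1\cap W^{2,p}$, $|Du|\le\varepsilon$, and $u$ is critical for $u\mapsto\mathcal F(\operatorname{graph}u)$. If $p=m$, then $u\in C^{1,\alpha}$.*

*Proof.* In both cases $P$ is continuous. Rotate so that $P(x_0)$ is the projection $\pi$ onto $\mathbb R^m$, and set $\phi=\pi f$. Near $x_0$ we have $|D\phi\,z|\ge c|z|$ a.e., for all $z\in\mathbb R^m$.

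If $f\in C^1$, then $\phi$ is a local diffeomorphism. If $p=m$, take $x\ne y$ near $x_0$, and put $B=B_{2|x-y|}(x)$ and $\Xi=(D\phi)_B$. The Morrey and Sobolev–Poincaré inequalities give
$$\frac{|\phi(x)-\phi(y)-\Xi(x-y)|}{|x-y|}+\operatorname{avg}_B|D\phi-\Xi|\le C\|D^2\phi\|_{L^m(B)}.$$
The right side is small. It follows first that $|\Xi z|\ge\frac c2|z|$, and then that $|\phi(x)-\phi(y)|\ge\frac c4|x-y|$. By invariance of domain, $\phi$ is open.

Put $u=\pi^\perp f\circ\phi^{-1}$. Then $(Du)\circ\phi=D(\pi^\perp f)(D\phi)^{-1}\in W^{1,p}$, so $u\in W^{2,p}$. Moreover $Du$ is a smooth function of $P\circ\phi^{-1}$ and vanishes at $\phi(x_0)$. This gives the remaining claims on $Du$, after shrinking the neighbourhood.

For $\psi\in C_c^\infty$, the variation $(0,\psi\circ\phi)$ lies in $W^{2,p}\cap W^{1,\infty}$, and $f+t(0,\psi\circ\phi)$ reparametrizes the graph of $u+t\psi$. The two have the same energy, by the chain rule and change of variables, since the term containing $D^2\phi$ is tangential. Hence $u$ is critical. ∎

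This proves **Theorem 2**. Since $p>m$ implies $f\in C^1$, and bi-Lipschitz maps preserve $\mathcal H^{m-2}$-null sets, it also reduces **Theorem 1** to Propositions 4.1 and 5.1.

In the next two sections $L,S,Y$ refer to the graph functional. Thus (2.2) holds for $\mathbb R^{n-m}$-valued $\varphi$.

## 4. Functionals of the mean curvature

**Proposition 4.1.** *Let $p>1$, $Z=H$ and $\mu\in\{0,1\}$. There is $\varepsilon(m,n,p)>0$ with the following property. Let $u\in W^{2,p}_{\rm loc}$ be critical, with $|Du|\le\varepsilon$. If $\mu=1$, then $u$ is analytic. If $\mu=0$, then $u$ has the regularity stated in Theorem 1(c).*

*Proof.* Put $h=g^{ij}\partial_{ij}u$ and $\Gamma=(I+Du\,Du^T)^{-1}$. Then $|H|^2=h\cdot\Gamma h$. Consequently $S^{ij}=g^{ij}w$, where
$$w=p\sqrt{\det g}\,(\mu+h\cdot\Gamma h)^{(p-2)/2}\,\Gamma h .\tag{4.1}$$
Equation (2.2) becomes
$$\partial_{ij}(g^{ij}w)=\partial_iY^i,\qquad |Y|\le C\langle D^2u\rangle^p.\tag{4.2}$$
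We have $|w|\le C\langle h\rangle^{p-1}$, $\;w\cdot h\ge c|h|^p-C$, and $|h|^{p-1}\le C(1+|w|)$. For concentric balls put
$$\lambda(r)=\big(\operatorname{avg}_{B_r}\langle D^2u\rangle^p\big)^{1/p}\ge1 .$$

*Step 1: a Caccioppoli inequality.* Let $v$ be $u$ minus an affine map, chosen so that $v$ and $Dv$ have mean zero on $B_{4r}$. Then $|Dv|+|v|/r\le C\varepsilon$. Test (2.2) with $\eta^{2p}v$, where $\eta$ is a cutoff for $B_{2r}\subset B_{4r}$. This gives
$$\int\eta^{2p}w\cdot h\le C\int\eta^{2p-2}\langle h\rangle^{p-1}\Big(\frac{|Dv|}r+\frac{|v|}{r^2}\Big)+C\varepsilon\int_{B_{4r}}\langle D^2u\rangle^p .$$
The Young and Poincaré inequalities now bound $\operatorname{avg}_{B_{2r}}|h|^p$ by the right side of (4.3) below. Since $|\Delta u-h|\le C\varepsilon|D^2u|$, the interior $L^p$ estimate for the Laplacian gives
$$\lambda(r)^p\le C\varepsilon\lambda(4r)^p+Cr^{-p}\operatorname{avg}_{B_{4r}}|Du-(Du)_{B_{4r}}|^p+C.\tag{4.3}$$
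For small $\varepsilon$ and $r\le\varepsilon$, it follows that
$$(r\lambda(r))^p\le\tfrac12(4r\lambda(4r))^p+C\varepsilon^p.$$
By iteration,
$$r\lambda(r)\le C\varepsilon\qquad\text{for }r\le r_0.\tag{4.4}$$
Here $C=C(m,n,p)$, while $r_0>0$ depends on $u$ and is locally uniform in the centre.

*Step 2: $w$ is almost harmonic.* Let $\gamma^{ij}$ be the inverse metric of the constant slope $(Du)_{B_r}$. By (4.2),
$$\gamma^{ij}\partial_{ij}w=\partial_{ij}\big((\gamma^{ij}-g^{ij})w\big)+\partial_iY^i\quad\text{in }B_r.$$
Extend $(\gamma^{ij}-g^{ij})w$ and $Y$ by zero outside $B_r$. Convolve the resulting right side with the fundamental solution of $\gamma^{ij}\partial_{ij}$, and call the result $w_1$. Then $w=w_0+w_1$ with $\gamma^{ij}\partial_{ij}w_0=0$ in $B_r$.

Use the Calderón–Zygmund estimate in $L^{p'}$ for the first term, and the local integrability of $|x|^{1-m}$ for the second. This yields
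$$\operatorname{avg}_{B_r}|w_1|\le C\big(\operatorname{osc}_{B_r}Du+r\lambda(r)\big)\lambda(r)^{p-1}.\tag{4.5}$$

*Step 3: Morrey decay.* Let $r\le r_0$ and $\lambda=\lambda(r)$. By (4.4) and (4.5), $\operatorname{avg}_{B_r}|w_1|\le C\varepsilon\lambda^{p-1}$. Consequently $\sup_{B_{r/2}}|w_0|\le C\lambda^{p-1}$. Hence $|h|\le C\lambda$ on $B_{r/2}$, outside a set of measure at most $C\varepsilon r^m$.

Fix $s\in(1,p)$ with $s>mp/(m+p)$. On $B_{r/2}$ we can write $\Delta u=F_1+F_2$, where
$$|F_1|\le C\lambda,\qquad\big(\operatorname{avg}_{B_{r/2}}|F_2|^s\big)^{1/s}\le C\varepsilon^{1/s-1/p}\lambda .$$
Write $u$ as a harmonic function plus the Newtonian potentials of $F_1$ and $F_2$. Estimate the Hessians of these potentials in $L^{4mp}$ and $L^s$ respectively. For $\theta\le1/16$ this gives
$$\big(\operatorname{avg}_{B_{4\theta r}}|D^2u|^s\big)^{1/s}\le C\big(\theta^{-1/(4p)}+\theta^{-m}\varepsilon^{1/s-1/p}\big)\lambda .$$
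Now apply (4.3) at radius $\theta r$, together with the Sobolev–Poincaré inequality:
$$\lambda(\theta r)\le C\big(\theta^{-1/(4p)}+\theta^{-m}(\varepsilon^{1/p}+\varepsilon^{1/s-1/p})\big)\lambda(r).$$
Choose first $\theta$ and then $\varepsilon$ so that $\lambda(\theta r)\le\theta^{-1/(2p)}\lambda(r)$.

From now on constants may depend on $u$ and on a compact set of centres. Iteration and Morrey's theorem give
$$\lambda(r)\le Cr^{-1/(2p)},\qquad\operatorname{osc}_{B_r}Du\le Cr^{1-1/(2p)}.$$

*Step 4: continuity of $w$.* Now (4.5) reads $\operatorname{avg}_{B_r}|w_1|\le Cr^{1/2}$. Let $I(\rho)=\inf_c\int_{B_\rho}|w-c|$. The gradient estimate for $w_0$ gives
$$I(\rho)\le C(\rho/r)^{m+1}I(r)+Cr^{m+1/2}\qquad(\rho\le r).$$
Hence $I(\rho)\le C\rho^{m+1/2}$, and $w\in C^{0,1/2}_{\rm loc}$ by Campanato's criterion.

*Step 5: higher regularity.* Solve (4.1) in the form $h=\Psi(Du,w)$. If $\mu=1$, the map $h\mapsto w$ is the gradient of a superlinear analytic function with positive definite Hessian, so $\Psi$ is analytic. If $\mu=0$, then
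$$\Psi=(p\sqrt{\det g})^{-1/(p-1)}(w\cdot\Gamma^{-1}w)^{(p'-2)/2}\,\Gamma^{-1}w .$$
This is locally Hölder with exponent $\min\{1,\frac1{p-1}\}$. It is analytic where $w\ne0$, and everywhere if $p=2$.

Schauder regularity for $W^{2,p}$ solutions [GT, Theorem 9.19], applied to
$$g^{ij}\partial_{ij}u=\Psi(Du,w),\tag{4.6}$$
gives $u\in C^{2,\alpha}$ for some $\alpha>0$. After decreasing $\alpha$, we have $g\in C^{1,\alpha}$ and $Y\in C^{0,\alpha}$. The mollifications $w_\delta$ satisfy
$$\partial_{ij}(g^{ij}w_\delta)=\partial_i\big[Y^i_\delta+\partial_j\big(g^{ij}w_\delta-(g^{ij}w)_\delta\big)\big].$$
The bracket is bounded in $L^2_{\rm loc}$ by Friedrichs' commutator lemma, so the energy estimate gives $w\in W^{1,2}_{\rm loc}$. Thus $w$ is a weak solution of
$$\partial_i(g^{ij}\partial_jw)=\partial_i(Y^i-w\,\partial_jg^{ij}),\tag{4.7}$$
and hence $w\in C^{1,\alpha}$. For $\mu=0$, (4.6) now gives the asserted $C^{2,\beta}$ regularity.

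Finally, suppose that $\mu=1$ or $p=2$, or restrict to the open set $\{H\neq0\}$. Then $L$ and $\Psi$ are analytic. If $u\in C^{l,\alpha}$ with $l\ge2$, then (4.7) gives $w\in C^{l-1,\alpha}$, and (4.6) gives $u\in C^{l+1,\alpha}$. So $u$ is a smooth solution of an analytic, strongly elliptic system. It is analytic by Morrey's theorem [Mo, Chapter 6]. ∎

## 5. The full second fundamental form

**Proposition 5.1.** *Let $p>1$. There is $\varepsilon(m,n,p)>0$ such that every $\mathcal E^p$-critical $u\in W^{2,p}_{\rm loc}$ with $|Du|\le\varepsilon$ is analytic outside a relatively closed $\mathcal H^{m-2}$-null set.*

Here $L(\xi,q)=\sqrt{\det g(\xi)}\,(1+\mathcal B_\xi(q,q))^{p/2}$, where $\mathcal B_\xi$ is a positive definite form depending analytically on $\xi$. For $|\xi|\le1$,
$$|D_\xi^aD_q^bL|\le C\langle q\rangle^{p-b}\quad(a+b\le3),\qquad D_q^2L\ge c\langle q\rangle^{p-2}.\tag{5.1}$$
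Put
$$V(q)=\langle q\rangle^{(p-2)/2}q,\qquad G(t)=(1+t^2)^{p/2}-1 .$$
The function $G$ is convex and doubling, with $G(t)\sim tG'(t)\sim t^2(1+t)^{p-2}$.

We use the standard comparisons (see [AF, G])
$$\int_0^1\langle q+\sigma(q'-q)\rangle^\gamma d\sigma\sim(\langle q\rangle+\langle q'\rangle)^\gamma\qquad(\gamma>-1)$$
and
$$|V(q)-V(q')|^2\sim(\langle q\rangle+\langle q'\rangle)^{p-2}|q-q'|^2\sim\langle q'\rangle^p\,G\Big(\frac{|q-q'|}{\langle q'\rangle}\Big).\tag{5.2}$$
By (5.1), these quantities are also comparable to $(S(\xi,q)-S(\xi,q'))\cdot(q-q')$.

We also need the following known fact. If $\nu$ is a probability measure and $\bar q=\int q\,d\nu$, then
$$\int|V(q)-V(\bar q)|^2d\nu\le C\inf_c\int|V(q)-c|^2d\nu.\tag{5.3}$$
It follows from the preceding comparisons and the identity, with $S_0=S(0,\cdot)$,
$$\int(S_0(q)-S_0(\bar q))\cdot(q-\bar q)\,d\nu=\tfrac12\iint\big(S_0(q(y))-S_0(q(y'))\big)\cdot\big(q(y)-q(y')\big)\,d\nu\,d\nu .$$

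### 5.1 Higher differentiability

**Lemma 5.2.** *If $\varepsilon$ is small, then $V(D^2u)\in W^{1,2}_{\rm loc}$.*

*Proof.* Write $q=D^2u$, $V=V(q)$ and $\tau_hv=v(\cdot+h)-v$. Fix $B_{3R}\Subset\Omega$ with $R\le1$, and let $0<t<R$. For $R\le s\le2R$ put
$$\omega(s)=\sup_{|h|\le t}\int_{B_s}|\tau_hV|^2<\infty.$$
We show that, whenever $R\le s<s+2\rho\le2R$,
$$\omega(s)\le C\varepsilon\,\omega(s+2\rho)+C_ut^2\rho^{-6}.\tag{5.4}$$
Here $C=C(m,n,p)$, and $C_u$ also depends on $\int_{B_{3R}}\langle q\rangle^p$. For small $\varepsilon$, the iteration lemma [G, Lemma 6.1] then gives $\omega(R)\le C_uR^{-6}t^2$, which proves the lemma.

*Step 1: the difference equation.* For $|h|\le t$ set
$$X=|\tau_hV|,\qquad d=|\tau_hDu|,\qquad U=\langle q\rangle+\langle q(\cdot+h)\rangle,\qquad\tilde U=U+d/t .$$
Since $d\le t\int_0^1|q(\cdot+\sigma h)|\,d\sigma$, we have $\int_{B_{2R}}\tilde U^p\le C_u$. By (5.1) and (5.2),
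$$\tau_hS\cdot\tau_hq\ge cX^2-CU^pd^2,\qquad U|\tau_hS|+|\tau_hY|\le CU^{p/2}(X+U^{p/2}d).$$
Test (2.2) with $\tau_{-h}(\eta^4\tau_hu)$, where $\eta$ is a cutoff for $B_s\subset B_{s+\rho}$. Using $|\tau_hu|\le t$ and Young's inequality, we get
$$\int_{B_s}X^2\le C\int_{B_{s+\rho}}\big(U^pd^2+\rho^{-2}U^{p-2}d^2+t^2\rho^{-4}U^p\big).$$
If $p\ge2$, the middle term is at most $t^2\rho^{-2}\tilde U^p$. If $p<2$, it is at most $\tilde U^pd^2$ where $\tilde U^p\ge\rho^{-2}$, and at most $t^2\rho^{-6}$ elsewhere. Thus
$$\int_{B_s}X^2\le C\int_{B_{s+\rho}}\tilde U^pd^2+C_ut^2\rho^{-6}.\tag{5.5}$$

*Step 2: comparison with a mollification.* Let $u_t$ be the mollification of $u$ at scale $t$. Put $q_t=D^2u_t$, $M=\langle q_t\rangle$, and
$$b_0^2=\operatorname{avg}_{|k|\le t}|\tau_kV|^2,\qquad b^2=b_0^2+|\tau_hV|^2+\int_0^1|\tau_{\sigma h}V|^2d\sigma .$$
Then $\int_{B_{s+2\rho}}b^2\le3\omega(s+2\rho)$. Apply (5.3) with $\nu$ the mollifier at $x$ and $c=V(q(x))$. With the triangle inequality, this gives
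$$|V(q)-V(q_t)|\le Cb_0.\tag{5.6}$$
Since $\langle q\rangle^p\sim1+|V(q)|^2$, it follows that $\tilde U^p\le C(M^p+b^2)$. Also $d\le\min\{2\varepsilon,t\tilde U\}$. Distinguishing the cases $b^2\ge M^p$ and $b^2<M^p$, we obtain
$$\tilde U^pd^2\le C\varepsilon^2b^2+Ct^2M^{p+2}.\tag{5.7}$$

*Step 3: interpolation.* Let $y=t|Dq_t|/M$. Then
$$y(x)\le C\operatorname{avg}_{B_t(x)}|q-q_t(x)|/M(x).$$
Jensen's inequality, (5.2) and (5.6) give $M^pG(y)\le Cb_0^2$. Since $|q_t|\le C\varepsilon/t$, we have $tM\le C$. Considering $y\le1$ and $y>1$ separately, we find
$$(tM)y\le C\big((tM)^2+G(y)\big).$$

Let $\zeta$ be a cutoff for $B_{s+\rho}\subset B_{s+2\rho}$. Integrate by parts once in $\int\zeta^2M^pq_t\cdot D^2u_t$, and use $|Du_t|\le\varepsilon$. This gives
$$\begin{aligned}t^2\int\zeta^2M^{p+2}&\le C\varepsilon\int\zeta^2M^p(tM)y+Ct^2\rho^{-1}\int\zeta M^{p+1}\\&\le\big(C\varepsilon+\tfrac14\big)t^2\int\zeta^2M^{p+2}+C\varepsilon\,\omega(s+2\rho)+C_ut^2\rho^{-2}.\end{aligned}$$
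Absorb the first term on the right. Together with (5.5) and (5.7), this proves (5.4). ∎

### 5.2 Excess decay

For a ball $B_r(x)$ put $Q=(D^2u)_{B_r(x)}$, $M=\langle Q\rangle$, $\kappa=rM$, and
$$\Phi(x,r)=\operatorname{avg}_{B_r(x)}G\Big(\frac{|D^2u-Q|}{M}\Big)+\kappa .$$
We use the classical blow-up method of partial regularity theory (see [G]). Because the excess is measured relative to $M$, no bound on $Q$ is needed.

**Lemma 5.3.** *There are $\theta,\delta\in(0,\frac14)$, depending only on $m,n,p$, with the following property. If $u$ is critical, $|Du|\le\delta$ on $B_r(x)$ and $\Phi(x,r)\le\delta$, then $\Phi(x,\theta r)\le\frac12\Phi(x,r)$.*

*Proof.* Fix $\theta$, to be chosen at the end. Suppose that the claim fails along a sequence with $\delta\to0$. We omit the index of the sequence and pass to subsequences freely. Put $\lambda^2=\Phi(x,r)$, so that $0<\kappa\le\lambda^2\le\delta$.

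*Step 1: rescaling.* Let $\xi_0=(Du)_{B_r(x)}$. Define $v$ on $B_1$, with mean zero, by
$$Du(x+ry)=\xi_0+rQy+\kappa Dv(y).$$
Then $Dv$ also has mean zero, and $D^2u=Q+MD^2v$. Moreover
$$\kappa(|v|+|Dv|)\le C\delta,\qquad\int_{B_1}G(|D^2v|)\le C\lambda^2.\tag{5.8}$$
A function $z$ with mean zero on $B_1$ satisfies $|z(y)|\le C\int|y-y'|^{1-m}|Dz(y')|\,dy'$. Fix $\gamma\in(1,m')$. Jensen's inequality and Young's convolution inequality then give
$$\|G(|v|+|Dv|)\|_{L^\gamma(B_1)}\le C\lambda^2.\tag{5.9}$$

Set
$$a(z)=M^{1-p}\big(S(\xi_0,Q+Mz)-S(\xi_0,Q)\big),\qquad\mathcal A=Da(0).$$
For $|z_0|\le\frac12$ we have $\langle Q+Mz_0\rangle\sim M$. So (5.1) and (5.2) show that $\mathcal A$ is uniformly bounded and positive definite, and that for all $z$,
$$\begin{gathered}(a(z)-a(z_0))\cdot(z-z_0)\ge cG(|z-z_0|),\qquad|a(z)-a(z_0)|\le CG'(|z-z_0|),\\|a(z)-\mathcal Az|\le CG(|z|).\end{gathered}\tag{5.10}$$
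For the last bound, use Taylor's formula when $|z|\le\frac12$ and the growth bound otherwise.

Equation (2.2) becomes
$$\int_{B_1}(a(D^2v)+e_1)\cdot D^2\varphi+e_2\cdot D\varphi=0,\tag{5.11}$$
where
$$e_1=M^{1-p}\big(S(Du,D^2u)-S(\xi_0,D^2u)\big),\qquad e_2=rM^{1-p}Y.$$
Put $\sigma=\kappa(1+|Dv|)$. Then $|Du-\xi_0|\le\min\{2\delta,\sigma\}$. Also $(1+t)^{p-1}\le C(1+G'(t))$ and $\min\{1,t\}\le CG'(t)$. Therefore
$$|e_1|\le C\delta G'(|D^2v|)+CG'(\sigma),\qquad|e_2|\le C\kappa\big(1+G(|D^2v|)\big).\tag{5.12}$$
By convexity and (5.9),
$$\int_{B_1}G(\sigma)\le C(\kappa^2+\kappa\lambda^2)\le C\lambda^4.\tag{5.13}$$

*Step 2: the limit.* Let $s=\min\{p,2\}$. By (5.8), $v/\lambda$ is bounded in $W^{2,s}$. Hence $v/\lambda\to v_\infty$ weakly in $W^{2,s}$ and strongly in $W^{1,s}$, and the functions and their gradients converge a.e.

By (5.10), (5.12), (5.13), Jensen's inequality and $G'(t)\le C(t+G(t))$,
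$$\|a(D^2v)-\mathcal AD^2v\|_{L^1}+\|e_1\|_{L^1}+\|e_2\|_{L^1}\le C(\delta\lambda+\lambda^2)=o(\lambda).$$
Dividing (5.11) by $\lambda$, we see that $v_\infty$ solves a uniformly elliptic system with constant coefficients. In particular $\|v_\infty\|_{C^3(B_{1/2})}\le C$.

Let $\Pi$ be the second-order Taylor polynomial of $v_\infty$ at $0$. Put $\tilde v=v-\lambda\Pi$ and $z_0=\lambda D^2\Pi$, so that $z_0\to0$.

*Step 3: the energy estimate.* Test (5.11) with $\varphi=\eta^{2p+2}\tilde v$, where $\eta$ is a cutoff for $B_\theta\subset B_{2\theta}$. By (5.8) and (5.9),
$$\int G(|D^2\varphi|)\le C_\theta\lambda^2,\qquad\|D\varphi\|_{L^1}\le C_\theta\lambda,\qquad\kappa\|D\varphi\|_{L^\infty}\le C_\theta\delta.$$
For every $\iota>0$ and $0\le\eta\le1$ we have the weighted Young inequality
$$\eta^{2p}G'(t_1)t_2\le\iota\,\eta^{2p+2}G(t_1)+C_\iota G(t_2).\tag{5.14}$$
This is immediate if $t_2\le c\iota\eta^2t_1$. Otherwise it follows from $G'(Kt)\le CK^pG'(t)$ for $K\ge1$.

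By (5.12), (5.13) and (5.14) with weight $1$, the terms with $e_1$ and $e_2$ in (5.11) are $o(\lambda^2)$. In the main term, subtract the constant $a(z_0)$ and use (5.10) and (5.14). This gives
$$\int_{B_\theta}G(|D^2\tilde v|)\le C\int_{B_{2\theta}}G\Big(\frac{|D\tilde v|}\theta+\frac{|\tilde v|}{\theta^2}\Big)+o(\lambda^2).$$
After division by $\lambda^2$, the integrand on the right is bounded in $L^\gamma$, by (5.9). It converges a.e. to
$$\frac p2\Big(\frac{|D(v_\infty-\Pi)|}\theta+\frac{|v_\infty-\Pi|}{\theta^2}\Big)^2\le C\theta^2 .$$
By Vitali's theorem, eventually $\operatorname{avg}_{B_\theta}G(|D^2v-z_0|)\le C\theta^2\lambda^2$.

By Jensen's inequality we may replace $z_0$ by $(D^2v)_{B_\theta}$. This mean tends to $0$, so the ratio of the values of $M$ at the radii $\theta r$ and $r$ tends to $1$. Hence eventually
$$\Phi(x,\theta r)\le(C_*\theta^2+2\theta)\lambda^2,$$
with $C_*=C_*(m,n,p)$. Choosing $\theta$ with $C_*\theta^2+2\theta<\frac12$ gives a contradiction. ∎

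### 5.3 Proof of Proposition 5.1

By the divergence theorem, $r|Q|\le C\varepsilon$. So (5.2), (5.3), Lemma 5.2 and Poincaré's inequality give
$$\Phi(x,r)\le Cr^{2-m}\int_{B_r(x)}|D[V(D^2u)]|^2+r+C\varepsilon .$$
Choose $\varepsilon\le\delta$ with $C\varepsilon\le\delta/2$. The first term on the right tends to $0$ as $r\to0$ for $\mathcal H^{m-2}$-a.e. $x$ [EG, §2.4.3]. If $m=2$, it does so for every $x$.

At such a point, $\Phi(x,r)<\delta$ for some $r$. By continuity, the same holds for all centres $y$ near $x$. Lemma 5.3 gives $\Phi(y,\theta^jr)\le2^{-j}\delta$ for all $j$.

Let $Q_j$ and $M_j$ belong to the ball $B_{\theta^jr}(y)$. Jensen's inequality gives
$$\operatorname{avg}_{B_{\theta^jr}(y)}|D^2u-Q_j|\le C2^{-j/2}M_j.$$
Thus $M_{j+1}\le(1+C2^{-j/2})M_j$, and the $M_j$ are bounded uniformly in $j$ and $y$. By Campanato's criterion, $u\in C^{2,\alpha}$ near $x$.

The difference quotients of $u$ then solve linear, strongly elliptic systems in divergence form with uniformly Hölder coefficients. Schauder theory gives $u\in C^\infty$ near $x$, and Morrey's theorem gives analyticity [Mo, Chapter 6]. ∎

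This completes the proof of Theorem 1.

## 6. Proof of Theorem 3

Identify $\mathbb R^{m(m+1)/2}$ with the symmetric $m\times m$ matrices. Consider the cone over the Veronese map,
$$f(x)=\frac{x\otimes x}{|x|}-\frac{|x|}mI .$$
Its metric is $\frac{m-1}m\,dr^2+2r^2g_{S^{m-1}}$, and $|D^2f|\le C/|x|$. So $f$ is a weak immersion for every $p<m$.

Since $f(-x)=f(x)$, it is not a graph near $0$. The projection $P$ is $0$-homogeneous, and the tangent vectors $f(x)$ span the trace-free matrices. For $m\ge3$ that space has dimension greater than $m$. Hence $P$ is nonconstant, and so discontinuous at $0$.

It remains to show that the distribution $\mathcal D=\partial_{ij}S^{ij}-\partial_iY^i$ vanishes. We have $f(Ox)=Of(x)O^T$ for $O\in O(m)$. Also, $f$ is fixed by the reflection across the hyperplane of trace-free matrices. The distribution $\mathcal D$ inherits both symmetries.

*Away from the origin.* Here $|Z|=\mathrm{const}/|x|$, so $\mathcal D$ is smooth; if $\mu=0$ and $Z\equiv0$, then $S=Y=0$. By the symmetries, $\mathcal D(x)$ is trace free and invariant under the stabilizer $O(m-1)$ of $x$. It is therefore a multiple of the tangent vector $f(x)$. By reparametrization invariance it is also normal. So $\mathcal D(x)=0$.

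*At the origin.* Let $\varphi\in C_c^\infty$, and let $\chi_\rho$ be a radial cutoff for $B_{\rho/2}\subset B_\rho$, with $\rho\le1$. Then
$$\mathcal D(\varphi)=\mathcal D\big(\chi_\rho\varphi(0)\big)+\mathcal D\big(\chi_\rho(\varphi-\varphi(0))\big).$$
The first term is a linear function of the matrix $\varphi(0)$. It is invariant under conjugation and under the reflection, so it is zero. By (2.1), the second term is bounded by
$$C\int_{B_\rho}\big(\rho^{-1}|x|^{1-p}+|x|^{-p}\big)\,dx\le C\rho^{m-p}.$$
Letting $\rho\to0$ gives $\mathcal D=0$. ∎
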